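\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mT}{\mathsf{T}}
\newcommand{\mB}{\mathsf{B}}
\newcommand{\ve}{\mathrm{v}}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\convd}{\,{\buildrel d \over \longrightarrow}\,}
\newcommand{\convp}{\,{\buildrel p \over \longrightarrow}\,}
\DeclareMathOperator{\cir}{circ}
\DeclareMathOperator{\df}{def}

\numberwithin{equation}{section}

\title{Longest Cycles in Random Planar Maps and Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_n$ be the length of a longest cycle in a random planar map with $n$
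edges, or in a random labelled planar graph with $n$ vertices. We prove that in
both models $X_n/n$ converges in probability to a constant $c>0$, and that
$(X_n-cn)/n^{2/3}$ converges to an Airy distribution of map type. The main tool
is a deterministic theorem that joins disjoint paths of a plane graph into a
single cycle.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{planar map} we mean a connected multigraph drawn on the sphere
without crossings, up to orientation preserving homeomorphism. It is
\emph{rooted} if one edge is distinguished and directed. We consider two random
models. The first is the uniform rooted planar map with $n$ edges, whose
enumeration is due to Tutte~\cite{Tu63}. The second is the uniform simple planar
graph on the vertex set $\{1,\dots,n\}$, whose enumeration is due to Gim\'enez
and Noy~\cite{GN}.

Many parameters of these models are now understood. For instance, Drmota, Noy and
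Stufler~\cite{DNS} showed that a random map has about
$\frac{5-\sqrt{17}}4\,n$ cut vertices. They gave one proof by local convergence
and one by generating functions. These two methods require a parameter that is
either visible in bounded neighbourhoods or compatible with a recursive
decomposition.

Cut vertices, together with cuts of two or three vertices, are what prevents a
planar graph from having long cycles, since $4$-connected planar graphs are
Hamiltonian~\cite{Tu56}. It is natural to ask how much these linearly many
obstacles cost. The length of a longest cycle, called the \emph{circumference},
escapes both methods: it is not local, it can collapse when one edge is deleted,
and it is NP-hard to compute. For $3$-connected planar graphs with $n$ vertices
its smallest possible order is $n^{\log_3 2}$, see~\cite{MM,CY}. Whether it is
linear in a random planar graph is a question from Noy's survey~\cite{Noy}. Our
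first result answers it with a law of large numbers.

\begin{theo}\label{Th1}
Let $X_n$ be the circumference of a random planar map with $n$ edges, or of a
random planar graph with $n$ vertices. In each model there is a constant $c>0$
such that
\[
\frac{X_n}{n}\convp c .
\]
\end{theo}

The number of blocks of a random map is asymptotically normal~\cite{DNS}. The
circumference is not. Its fluctuations have order $n^{2/3}$, and they are entirely
accounted for by the part of the map or graph that the cut vertices separate from
the largest block. Let $Y_n$ be the size of that block, measured in edges for maps
and in vertices for graphs. It is known~\cite{BFSS,GNR} that $Y_n/n\convp\alpha$,
where $\alpha=1/3$ for maps and $\alpha\approx0.96$ for graphs. Let $\mathsf A$
have the \emph{Airy distribution of map type}, the $3/2$-stable law with density
\[
\mathcal A(x)=2e^{-2x^3/3}\left(x\,\mathrm{Ai}(x^2)-\mathrm{Ai}'(x^2)\right).
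\]

\begin{theo}\label{Th2}
In both models
\begin{equation}\label{eqTh2}
X_n=\frac c\alpha\,Y_n+o_p(n^{2/3}).
\end{equation}
Consequently there is a constant $c'>0$ such that
\[
\frac{X_n-cn}{c'\,n^{2/3}}\convd \mathsf A .
\]
\end{theo}

The constant $c$ arises from approximate additivity, and we have no closed
formula for it.

Both theorems rest on a deterministic result. In a plane graph, a \emph{chain} is
a sequence of vertices in which consecutive ones lie on a common face. Let
$d(u,v)$ be the least number of steps in a chain from $u$ to $v$. A set of
vertices is \emph{linked} if any two of its elements are joined by a chain inside
the set. For an integer $s\ge1$ let $K(v,s)$ be the union of the closed faces
incident with a vertex $u$ such that $d(u,v)<s$. The \emph{holes} of $K(v,s)$ are
the components of its complement in the sphere.

\begin{theo}\label{Th3}
There is an absolute constant $C$ with the following property. Let $G$ be a simple
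$2$-connected plane graph with at most $N$ vertices, and let $R\ge C\log^3N$. Let
$\cP$ be a family of disjoint paths whose ends lie in a linked set $H$, and let
$Z$ be a set of edges of $\cP$. Suppose that, for every $v\in H$, the set $Z$ is
contained in the union of two holes of $K(v,R)$. Then some cycle of $G$
contains~$Z$.
\end{theo}

Two holes cannot be replaced by three, as three branches attached to a $2$-cut
show. On the other hand we do need two. Balls with two large holes occur in random
maps, and losing the smaller hole would cost as much as the fluctuations that we
want to identify.

The closest earlier results known to us concern other models. Random simple
triangulations have linear cycles because they have a giant $4$-connected
component~\cite{BRW}. For the binomial random graph with large constant average
degree, Anastos and Frieze~\cite{AF} proved a law of large numbers for the
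circumference, and Anastos, Erde, Kang and Pfenninger~\cite{AEKP} proved a central
limit theorem.

Several ingredients of our proof have a history. The exchange of three parallel
paths in Lemma~\ref{le:collar} is a form of the patching lemma for the travelling
salesman problem~\cite{Ar}. Minimising the number of edges off a family of
concentric cycles is a device from the theory of disjoint paths~\cite{AK}. That
logarithmically many concentric cycles suffice to reroute a cycle through given
terminals was shown by Gahlawat, Rathod and Zehavi~\cite{GRZ}, and
Lemma~\ref{le:collar} is a variant of this. The plan of cutting a random instance
into independent pieces and patching their solutions goes back to Beardwood,
Halton and Hammersley~\cite{BHH}.

Section~\ref{sec:gf} collects the results that we quote. Theorem~\ref{Th3} is
proved in Section~\ref{sec:comb}. In Section~\ref{sec:prob} we apply it to random
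$3$-connected maps with random edge weights. Theorems~\ref{Th1} and~\ref{Th2}
follow in Section~\ref{sec:limit}.

\section{Decompositions of Planar Maps and Graphs}\label{sec:gf}

\subsection{Components and quadrangulations}

We write $\ve(G)$ and $\ed(G)$ for the numbers of vertices and edges. A
\emph{network} is obtained from a $2$-connected planar map or graph by deleting a
directed edge, whose ends become the \emph{poles}. For graphs the poles are
unlabelled and the edge may also be kept. A single edge is a network.

Tutte's decomposition splits each block along $2$-cuts into cycles, bundles of
parallel edges, and simple $3$-connected graphs with at least four vertices. The
latter are the \emph{$3$-connected components}. If $T$ is one of them, then the
block is recovered by substituting a network for each edge of $T$. To recover a
whole map one substitutes \emph{fillings}, that is, networks in which a rooted map
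(possibly without edges) has been inserted after each half-edge. We denote by
$\cT(M)$ the disjoint union of the $3$-connected components of a map $M$. It has at
most $3\ed(M)$ edges.

The quadrangulation $Q(M)$ has a black vertex for each vertex of $M$, a white
vertex for each face, and an edge for each corner. If $T$ is a $3$-connected
component, then $Q(T)$ is a subgraph of $Q(M)$ whose faces are bounded by
$4$-cycles. Replacing each excursion into such a face by at most two of its edges
gives the following observation.

\begin{itemize}
\item[(P)] A path of $Q(M)$ between two vertices of $Q(T)$ can be replaced by a
path of $Q(T)$, each vertex of which is equal or adjacent in $Q(T)$ to a vertex of
the original path.
\end{itemize}

\begin{lemma}\label{le:local}
There is an absolute constant $c_0$ such that, for every vertex $u$ of $M$, the
copies of $u$ in $\cT(M)$ and the edges at these copies are determined by the ball
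of radius $c_0$ around $u$ in $Q(M)$, with its cyclic orders of edges. Each copy is
specified by naming two further vertices at distance $2$ from $u$ in $Q(M)$.
\end{lemma}

\begin{proof}
Call two black vertices \emph{inseparable} if no cycle of $Q(M)$ of length at most
$4$ has them strictly on different sides. Minimal separators of a plane graph lie
on closed curves, so this says that no set of at most two other vertices separates
them in $M$. Hence the vertex sets of the $3$-connected components are the maximal
pairwise inseparable sets with at least four elements. Two of them share at most
two vertices. For vertices at bounded distance, inseparability can be read off from
the way in which short cycles cross a short path between them.

A component containing $u$ has at least three further vertices at distance $2$ from
$u$. So the copies of $u$ correspond to the maximal pairwise inseparable sets of at
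least four black vertices that contain $u$ and lie within distance $2$ of it. Copies
of two vertices at distance $2$ belong to the same component $T$ if and only if the
union of their sets is pairwise inseparable. They are then adjacent if and only if
they lie on two common faces of $T$. Finally, the faces of $T$ are the white
vertices with at least three neighbours in $T$.
\end{proof}

\subsection{Enumerative results}

We use the following known facts.

\begin{itemize}
\item[(A)] Fix $\lambda>0$ and give each map the weight $\lambda^{\ve(M)}$. There
are constants $\rho$ and $D=D(\lambda)$ such that rooted maps with $m$ edges have
total weight $\Theta(m^{-5/2}\rho^{-m})$, and rooted $3$-connected maps with $k$
edges have total weight $\Theta(k^{-5/2}D^{-k})$. The substitution is critical: $D$
is the total weight of all fillings, when each edge has weight $\rho$ and each
vertex other than the poles has weight $\lambda$. See \cite{BGW,CFGN,St}. We let
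$\mT_k$ be a rooted $3$-connected map with $k$ edges, chosen with probability
proportional to its weight.

\item[(B)] For every $\eps>0$ there is $\delta>0$ such that, for large $k$, the
diameter of $\mT_k$ exceeds $k^{1/4+\eps}$ with probability at most
$\exp(-k^\delta)$. The same holds for the weighted general map with $k$ edges.
See~\cite{CFGN}.

\item[(C)] Let $\mB_n$ be a uniform rooted $2$-connected map with $n$ edges, or a
uniform $2$-connected planar graph with $n$ labelled vertices. The number of these
objects rooted at an edge, divided by $n!$ for graphs, is
$\Theta(n^{-5/2}\rho_2^{-n})$. Let the \emph{size} of a network be its number of
edges (for maps) or of vertices other than the poles (for graphs). Then the sum of
$\rho_2^{\rm size}$ over all networks, with the usual factorials for graphs, equals
$D(\lambda)$. Here $\lambda=1$ for maps and $\lambda=\rho_2$ for graphs.
See~\cite{Tu63,BGW}. For some $\delta_0>0$, with probability tending to one $\mB_n$
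has a $3$-connected component with at least $\delta_0n$ edges.
See~\cite{GW,GNR,FP}.

\item[(D)] For random maps and random connected planar graphs there is $b>0$ such
that
\[
\PP(Y_n=\lfloor\alpha n+xn^{2/3}\rfloor)\sim n^{-2/3}\,b\,\mathcal A(bx)
\]
uniformly for bounded $x$. Given its size, the largest block is uniform, and all
other blocks have size $o_p(n)$. See~\cite{GW,BFSS,GNR}. The largest connected
component of a random planar graph has $n-O_p(1)$ vertices, see~\cite{GN,GNR}.
\end{itemize}

\section{A combinatorial approach to long cycles}\label{sec:comb}

In this section $G$ is a simple $2$-connected plane graph with at most $N$ vertices,
and
\[
\ell=\lceil4\log_2N\rceil+5,\qquad r=\ell^3 .
\]
A \emph{system} is a subgraph whose components are paths with at least one edge.
Isolated vertices created by deletions are always discarded. An edge lies in a
region if its interior does.

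The vertices of $K(v,s)$ are those at distance at most $s$ from $v$. Its faces can
be listed so that each shares an edge with an earlier one, and so its graph is
$2$-connected. Hence every hole is an open disc bounded by a cycle. We call this
cycle its \emph{ring}. The vertices of the ring are at distance exactly $s$ from $v$,
and a chain can leave the hole only through the ring. The closure of a hole of
$K(v,s+1)$ lies in a hole of $K(v,s)$, and
$K(u,s)\subseteq K(v,s+d(u,v))$.

\subsection{Rerouting between concentric cycles}

\begin{lemma}\label{le:collar}
Let $C_0,\dots,C_\ell$ be disjoint cycles bounding open discs
$\Delta_0\subset\dots\subset\Delta_\ell$, and let $\cP$ be a system with no end in
$\Delta_\ell\setminus\Delta_0$. Then there is a system with the same edges in
$\Delta_0$ that is contained in $\Delta_{\ell-1}$, apart from at most two ends on
$C_{\ell-1}$, and whose other ends lie in $\Delta_0$.
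\end{lemma}

\begin{proof}
Call a system \emph{admissible} if it lies in the closure of $\Delta_\ell$, has the
same edges in $\Delta_0$ as $\cP$, has all its ends in $\Delta_0\cup C_\ell$, and has
an edge in $\Delta_0$ on each of its paths. Restricting $\cP$ to the closure of
$\Delta_\ell$ and dropping superfluous paths gives one. Choose an admissible system of
least \emph{cost}, the cost being the number of edges outside
$C_0\cup\dots\cup C_\ell$.

Removing $\Delta_0$ from this system leaves disjoint paths, possibly single vertices.
Such a path is a \emph{bump} if the system continues into $\Delta_0$ at both of its
ends. Otherwise it is a \emph{leg} and ends on $C_\ell$. Draw a closed curve just inside
$C_0$, and prolong bumps and legs along the system until they reach it. A bump $\beta$
and an arc of this curve, the \emph{base}, bound a closed disc $D_\beta$ in the annulus
between the curve and $C_\ell$. These discs are nested or disjoint, and they contain no
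legs. The \emph{height} of $\beta$ is the largest $j$ such that $\beta$ meets $C_j$. A
bump inside $D_\beta$ is not higher than $\beta$.

\emph{Claim 1. If $\beta$ has height $j\ge1$, then another bump in $D_\beta$ has height
at least $j-1$.} Let $x\in\beta\cap C_j$. Since $C_{j-1}$ separates $x$ from the base,
one of the arcs of $C_{j-1}$ through the interior of $D_\beta$ separates $x$ from the
base within $D_\beta$. If the claim fails, the interior of this arc avoids the system.
We may then substitute the arc for the part of $\beta$ between its ends. That part joins
$C_{j-1}$ to $C_j$, so the cost decreases, a contradiction.

\emph{Claim 2. If $\beta_1$ has height $j\ge4$, then $D_{\beta_1}$ contains two bumps of
height at least $j-4$ with disjoint discs.} Otherwise the bumps of height at least $j-4$
in $D_{\beta_1}$ are nested. Let $\beta_1,\beta_2,\beta_3$ be the three outermost ones. By
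Claim~1 they exist and meet $C_{j-2}$. Let $a_i,b_i$ be the ends of $\beta_i$, named so
that $a_1,a_2,a_3$ lie at the same end of the strip between $\beta_1$ and $\beta_3$. Each
of $C_{j-4},C_{j-3},C_{j-2}$ contains an arc that crosses the strip from $\beta_1$ to
$\beta_3$. Call these disjoint arcs $R_1,R_2,R_3$, in their order starting from the end
that contains the $a_i$. Each meets $\beta_2$, and none meets any further bump or leg.

Consider the following three disjoint paths.
\begin{itemize}
\item Follow $\beta_2$ from $a_2$ to its first point on $R_1$, then $R_1$ to $\beta_3$,
then $\beta_3$ to $a_3$.
\item Follow $\beta_2$ from $b_2$ to its first point on $R_3$, then $R_3$ to $\beta_1$,
then $\beta_1$ to $b_1$.
\item Follow $\beta_1$ from $a_1$ to $R_2$, then $R_2$, then $\beta_3$ to $b_3$.
\end{itemize}
They realise the matching $\mu_1=\{a_2a_3,b_1b_2,a_1b_3\}$ in place of
$\mu_0=\{a_1b_1,a_2b_2,a_3b_3\}$. They cost less than the three bumps, because the part
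of $\beta_3$ between $R_1$ and $R_2$ is no longer used. Exchanging the roles of $\beta_1$
and $\beta_3$ realises $\mu_2=\{a_1a_2,b_2b_3,a_3b_1\}$, also at lower cost. We obtain a
contradiction once we know that one of the two substitutions creates no cycle.

The rest of the system induces a partial matching $\nu$ on the six points. Since
$\nu\cup\mu_0$ has no cycle, $\nu$ has at most two pairs. The sides of the hexagon
$a_1a_2a_3b_1b_2b_3$ belong alternately to $\mu_2$ and $\mu_1$, and its long diagonals
form $\mu_0$. If $\nu\cup\mu_i$ has a cycle, then either $\nu$ contains a side from
$\mu_i$, or $\nu$ has two pairs and the two unmatched points form a side from $\mu_i$.
Suppose that this happens for both $i=1$ and $i=2$. The second alternative cannot hold
for both. If the first holds for both, then $\nu$ consists of two opposite sides. In the
mixed case $\nu$ matches four consecutive points and contains the middle side, so its
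other pair is a long diagonal. In either case $\nu\cup\mu_0$ has a cycle. This proves
Claim~2.

By induction, the disc of a bump of height at least $4i$ contains at least $2^i$ bumps.
There are at most $N$ bumps, so none meets $C_{\ell-1}$. Suppose that two different paths
have legs. Then some arc of $C_{\ell-1}$ joins legs of different paths and is otherwise
disjoint from the system. Adding it and deleting the outer parts of these two legs lowers
the cost. Hence there are at most two legs. We stop each at its first vertex on
$C_{\ell-1}$.
\end{proof}

\subsection{The case of one hole}

In the next two lemmas $\cP$ is a system with all its ends in a linked set $H$, $o$ is a
vertex of $H$, and $Z$ is a non-empty set of edges of $\cP$.

\begin{lemma}\label{le:one}
Suppose that $Z$ lies in a single hole of $K(v,r)$ for every $v\in H$. Then some cycle
contains $Z$ and $o$.
\end{lemma}

\begin{proof}
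We modify the system by a sequence of moves. A \emph{move} has a centre $v\in H$ and a
radius $s$ with $2\le s<r-\ell$. Let $A_s$ be the hole of $K(v,s)$ that contains $Z$, and
let $n_s$ be the number of ends of the current system outside $A_s$.

First we \emph{push} each end in $A_s\setminus A_{s+\ell}$: we shorten its path until the
end leaves this set or the path disappears. Then we apply Lemma~\ref{le:collar} with
$\Delta_i=A_{s+\ell-i}$. The result lies in $A_{s+1}$, apart from at most two ends on its
ring. The part of $G$ in the complementary closed disc is $2$-connected. By Menger's
theorem we can prolong these ends disjointly to $v$ and, if there are two, to a neighbour
of $v$. We call the resulting ends \emph{active} and all other ends \emph{passive}.

A move keeps $Z$, removes the $n_s$ ends outside $A_s$, and creates no new passive end. A
pushed end that survives is at distance at most $s+\ell+1$ from $v$.

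A \emph{sweep} consists of moves at the successive vertices of a chain in $H$ that starts
and finishes at $o$ and visits all of $H$. Active ends are within distance $2$ of the next
centre, so the next move removes them. Thus there are never more than two.

Put $s_i=2+i(\ell^2+1)$. In sweep number $i=0,1,\dots$ we choose the radius of each move
from $s_i,s_i+\ell,\dots,s_i+(\ell-1)\ell$ so that
\begin{equation}\label{eq:window}
4(n_{s+\ell}-n_s)\le\max(n_s-2,0).
\end{equation}
This is possible. If \eqref{eq:window} fails, then $n_{s+\ell}>n_s$ and
$n_{s+\ell}-2>\frac54(n_s-2)$, so $\ell$ consecutive failures would give more than
$(5/4)^{\ell-3}>N$ ends. By \eqref{eq:window}, a move removes at least four times as many
passive ends as it pushes.

Suppose that all passive ends are within distance $s_i$ of $H$ before sweep $i$, as they are
for $i=0$. Any of them that is never pushed is removed during the sweep. Hence at most a
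quarter of them survive, and these are within distance $s_{i+1}$ of $H$. After
$\lfloor\log_4N\rfloor+1$ sweeps no passive end remains, and all radii used satisfy
$s+\ell<r$. The system is now a single path from $o$ to a neighbour of $o$, and we close it.
\end{proof}

\subsection{Proof of Theorem~\ref{Th3}}

We first prove a rooted version.

\begin{lemma}\label{le:rooted}
Suppose that, for every $v\in H$, the set $Z$ has no edge in $K(v,11r)$ and meets at most one
hole of $K(v,11r)$ that does not contain $o$. Then some cycle contains $Z$ and $o$.
\end{lemma}

\begin{proof}
We use induction on $|Z|$. For $v\in H$ let $Z_v$ be the set of edges of $Z$ that are not in
the hole of $K(v,2r)$ containing $o$, with $Z_v=Z$ if $o\in K(v,2r)$. Call $v$ \emph{thin} if
$\emptyset\ne Z_v\ne Z$. For thin $v$ the hypothesis shows that $Z_v$ lies in a single hole of
$K(v,11r)$, and that $Z\setminus Z_v$ lies in a hole containing $o$. Therefore:
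\begin{itemize}
\item[($*$)] If $v$ is thin and $d(x,v)+s\le11r$, then $Z_v$ lies in a single hole of $K(x,s)$,
and $Z\setminus Z_v$ lies in the hole of $K(x,s)$ that contains $o$.
\end{itemize}

Let $Z_1,\dots,Z_k$ be the maximal sets among the $Z_v$ with $v$ thin; possibly $k=0$. Choose
$v_i\in H$ with $Z_{v_i}=Z_i$ as close to $o$ as possible. Let $D_i$ be the closed disc
complementary to the hole of $K(v_i,4r)$ containing $o$. By ($*$), $D_i$ contains $Z_i$ and is
disjoint from the other edges of $Z$, and $d(v_i,v_j)>9r$ for $i\ne j$. So the rings
$\partial D_i$ are disjoint. The discs avoid $o$, and by maximality they are not nested. Hence
they are disjoint.

By induction $Z_i$ lies on a cycle $\Gamma_i$ through $o$. Delete from $\cP$ all vertices in
the discs $D_i$, and for each $i$ add the edges of $\Gamma_i$ in $D_i$. This gives a system that
contains $Z$. Its ends lie in the set $H'$ formed by the rings $\partial D_i$ and by those
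vertices outside the discs that belong to $H$ or are adjacent to one of these rings. The set
$H'$ is linked and contains $o$. By Lemma~\ref{le:one} it suffices to show that $Z$ lies in a
single hole of $K(x,r)$ for every $x\in H'$.

Suppose that this fails for $x$. There is a thin vertex $v$ with $d(x,v)\le4r+1$. Indeed, if $x$
is on or next to a ring, then some $v_i$ will do. Otherwise $x\in H$, and the hypothesis shows
that $x$ itself is thin. By ($*$), the set $Z_v$ and the vertex $o$ lie in different holes of
$K(x,r)$. Choose $i$ with $Z_v\subseteq Z_i$. Since $x$ is not in the interior of $D_i$, we have
$d(x,v_i)\ge4r$. So $K(x,r)$ lies in the hole of $K(v_i,2r)$ containing $o$. The complement of
that hole is connected and contains $v_i$ and $Z_i$. Thus $K(x,r)$ separates both $v_i$ and $Z_i$
from $o$.

As $H$ is linked, it has a vertex $u$ in $K(x,r)$. Then $K(u,2r)\supseteq K(x,r)$, so
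$Z_u\supseteq Z_i$. On the other hand ($*$) gives $Z_u\subseteq Z_v$. Hence $Z_u=Z_i$. A shortest
chain from $v_i$ to $o$ meets $K(x,r)$ after at least $3r$ steps, at a vertex within distance $2r$
of $u$. So $d(u,o)<d(v_i,o)$, contrary to the choice of $v_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th3}]
We may assume that $R=23r$ and $Z\neq\emptyset$. If Lemma~\ref{le:one} does not apply, there is
$o\in H$ such that $Z=Z'\cup Z''$, with $Z'$ and $Z''$ non-empty and in different holes $A'$ and
$A''$ of $K(o,r)$. Each of the two sets lies in a single hole of $K(o,23r)$.

We check that $Z'$ satisfies the hypothesis of Lemma~\ref{le:rooted}. Let $u\in H$ and suppose that
$Z'$ meets two holes of $K(u,11r)$. Then $d(u,o)>12r$, so $K(u,11r)$ is disjoint from $K(o,r)$, and
it must lie in $A'$. The complement of $A'$, which contains $o$ and $Z''$, then lies in one hole of
$K(u,11r)$. Since $Z$ meets only two holes, this is one of the two that $Z'$ meets, as required.

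So $Z'$ lies on a cycle through $o$. Delete $o$ from it, and apply Lemma~\ref{le:collar} to the holes
of $K(o,r+\ell),\dots,K(o,r)$ that contain $Z'$. We obtain a cycle $C'\subset A'$ and a path containing
$Z'$ that has both ends on $C'$ and otherwise lies inside it. In the same way we obtain
$C''\subset A''$ and a path containing $Z''$. Since $G$ is $2$-connected, two disjoint paths join $C'$
to $C''$. In the union of these two paths with $C'$ and $C''$, no single vertex separates the two ends
on $C'$ from the two ends on $C''$. By Menger's theorem the ends can be joined by two disjoint paths,
which completes the cycle.
\end{proof}

\subsection{Weighted graphs}

Let $n$ be large and, from now on, $R=\lceil\log^4n\rceil$. Let $T$ be a $3$-connected plane graph with
at most $2n$ vertices and with edge weights $w(e)\ge0$. We write $\cir_w(T)$ for the largest weight of a
cycle, and
\[
\df(T)=\sum_ew(e)-\cir_w(T)
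\]
for the \emph{deficiency}. The \emph{parts} at a vertex $v$ are the edge sets of the holes of $K(v,R)$
and the single edges of $K(v,R)$. They partition the edges of $T$. For $i=1,2$ let $t_i(v)$ be the total
weight outside the $i$ heaviest parts at $v$.

\begin{lemma}\label{le:weighted}
Let $\cP$ be a system in $T$ with all its ends in a linked set $H$. Let $W$ be the total weight of the
edges that neither belong to $\cP$ nor have an end in $H$. Then
\begin{equation}\label{eq:def}
\df(T)\le W+\sum_{v\in H}t_2(v).
\end{equation}
Moreover, every edge lies on a cycle of weight at least
$\cir_w(T)-(\operatorname{diam}T+2)\max_vt_1(v)$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of edges that belong to $\cP$ or have an end in $H$, and that lie in one of the two
heaviest parts at every $v\in H$. For \eqref{eq:def} it suffices to put $Z$ on a cycle, and we may assume
that $|Z|\ge2$.

Delete from $\cP$ all edges with an end within distance $1$ of $H$, and then add $Z$. For $v\in H$ at most
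two edges of $Z$ lie in $K(v,2)$. So all degrees are at most two. There is no cycle either, since it would
pass through some $v\in H$ and have three edges of $Z$ in $K(v,2)$. We have thus obtained a system containing
$Z$. Its ends lie in the linked set $H'$ of vertices within distance $2$ of $H$.

Replace every edge $uv\in Z$ by a path $u\,u_R\cdots u_1v_1\cdots v_R\,v$, and for each $i$ join $u_i$ to $v_i$
by two further paths of length two, one on each side. The new graph is $2$-connected and has $O(Rn)$ vertices,
and distances between old vertices are unchanged. For $x\in H'$, no middle edge $u_1v_1$ lies in $K(x,R-2)$,
and middle edges coming from the same old hole lie in the same new hole. Hence the middle edges lie in at most
two holes. By Theorem~\ref{Th3} they lie on a cycle. This cycle traverses each inserted graph from $u$ to $v$,
and so it gives a cycle of $T$ through $Z$.

For the last statement let $e_0$ be an edge and $\Gamma$ a heaviest cycle. Take a shortest path from an end of
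$e_0$ to a vertex $x$ of $\Gamma$, and an edge $xy$ of $\Gamma$. Let $H$ consist of $y$ and the vertices of the
path, and let $\cP=\Gamma-xy$. Now give $e_0$ a weight exceeding the total weight of $T$. The new $t_2(v)$ is at
most the old $t_1(v)$, and the new heaviest cycle contains $e_0$. So \eqref{eq:def} gives the claim.
\end{proof}

\section{A probabilistic approach to the $3$-connected components}\label{sec:prob}

Fix $\lambda>0$. In this section the edges of all $3$-connected maps and components carry independent copies of
a weight $w\ge0$ with
\begin{equation}\label{eq:tail}
\PP(w>x)=O(x^{-3/2}).
\end{equation}
Put $I_n=[n,n+n^{2/3}]$. We call a sequence of events $\cE_k$ \emph{rare} if
$\sum_{k\in I_n}\PP(\cE_k)=o(n^{2/3})$. Our aim is the following result.

\begin{prop}\label{pr:core}
For $\varphi\in\{\df,\ve\}$ there is a constant $\kappa_\varphi$ such that, for every $\eps>0$ and uniformly in
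$x>0$,
\begin{equation}\label{eq:core}
n^{-2/3}\sum_{k\in I_n}\PP\left(|\varphi(\mT_k)-\kappa_\varphi k|>x\right)=O\left(n^{5/4+\eps}x^{-2}\right).
\end{equation}
Moreover, it is rare that some edge of $\mT_k$ lies on no cycle of weight at least $\cir_w(\mT_k)-k^{0.95}$.
\end{prop}

We shall sum $\varphi$ over all $3$-connected components of a general map, because general maps can be cut into
independent pieces along short paths. Throughout, $\eps$ is an arbitrarily small positive constant that may change
from line to line, and $n$ is large. A probability is \emph{negligible} if it is smaller than every power of $1/n$.

\subsection{Labelled trees}

A \emph{labelled tree} is a rooted plane tree with integer labels on its vertices. The labels differ by at most one
along each edge, and the root has label $0$ or $1$. Vertices with even label are black and the others are white.
Under $\PP_m$ we choose a labelled tree $\tau$ with $m$ vertices, with a weight $\lambda$ for each black vertex. This
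law is invariant under re-rooting, the labels being shifted by an even number.

Schaeffer's construction~\cite{CS} joins each corner of $\tau$ to its \emph{successor}. This is the next corner in
contour order with a smaller label, or an extra vertex $v^*$ if there is none. The new edges form a quadrangulation
$Q=Q(M)$. Up to a shift, the labels are the distances from $v^*$ in $Q$, and the ends of an edge of $\tau$ are at
distance at most $2$ in $Q$. Up to bounded factors, $M$ has the law of the weighted map with $m-1$ edges, and $v^*$
is a uniform vertex of $Q$; see also~\cite{CFGN}.

The generating functions of trees with a black and with a white root satisfy
\[
A=\frac{\lambda z}{1-A-2B},\qquad B=\frac z{1-2A-B}.
\]
At their common square root singularity they define a critical two-type Galton--Watson tree with geometric numbers of
children. For either root colour it has $m$ vertices with probability $\Theta(m^{-3/2})$. The law $\PP_m$ is a mixture
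of the two conditioned laws, with both coefficients bounded below.

\begin{lemma}\label{le:regular}
There is $\beta\in(0,2)$ such that, uniformly in $m\le2n$, the following statements hold except with negligible
$\PP_m$-probability.
\begin{itemize}
\item[(i)] The tree $\tau$ has degrees at most $\log^2n$ and diameter at most $n^{1/2+\eps}$, and its number of black
corners is within $n^{1/2+\eps}$ of $\beta m$.
\item[(ii)] The diameter of $Q$ is at most $n^{1/4+\eps}$, and each $3$-connected component $T$ has diameter at most
$\ed(T)^{1/4}n^\eps$.
\item[(iii)] Every ball of radius $s\ge1$ in $Q$ has at most $s^6\log^3n$ vertices.
\end{itemize}
\end{lemma}

We call trees with these properties \emph{regular}.

\begin{proof}
Conditioning on the size costs only a polynomial factor. Split the Galton--Watson tree into clusters, each consisting of a
black vertex and the white descendants reached from it through white vertices. (A white root gives one extra cluster.) The
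clusters, with their edges to black children, are independent and identically distributed, have exponential tails, and form
a critical Galton--Watson tree. So (i) follows from the height bound of~\cite{ADJ} and Bernstein's inequality.

By (A), the expected number of components with $k$ edges that have a given property is at most $n^{O(1)}$ times the
probability that $\mT_k$ has it. So (ii) follows from (B), sizes below $n^\eps$ being trivial.

For (iii), note that the black vertices with a white parent also form a critical Galton--Watson process with finite variance.
Hence with probability $\Omega(s^{-2})$ some branch has at least $s^2$ changes of colour. Given the colours, the label increments
at these changes are independent uniform signs. The tree has more than $Cs^4$ vertices with probability $O(C^{-1/2}s^{-2})$. So,
for large $C$, with probability $\Omega(s^{-2})$ it has at most $Cs^4$ vertices and contains a label more than $s$ below that of
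the root.

Now fix $a$ and explore the tree in depth-first order. Whenever we reach a label at most $a+s$, we have conditional probability
$\Omega(s^{-2})$ of finding a label below $a$ within the next $Cs^4$ vertices. So it is negligible that the minimum is $a$ and that
$s^6\log^3n-1$ or more labels are at most $a+s$. Summing over $a$ and $s$ proves (iii) for balls around $v^*$. Changing the centre
costs a factor $O(n)$.
\end{proof}

\subsection{The holes of a ball}

\begin{lemma}\label{le:holes}
Fix $p\in(2,3)$. Uniformly in $m\le n$,
\[
\EE_m\sum_{v\in\cT(M)}\left(t_2(v)^p+t_1(v)^{p/2}\right)\le n^{1+\eps},
\]
where $t_i(v)$ refers to the component containing $v$.
\end{lemma}

\begin{proof}
We write $L$ for powers of $\log n$, which may change from line to line. Irregular trees contribute a negligible amount. Indeed, $t_2$
is at most $3n$ times the third largest edge weight, $t_1$ is at most the total weight, and by \eqref{eq:tail} the relevant moments of
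these are polynomial in $n$. For a regular tree each vertex has at most $L$ copies in $\cT(M)$, by Lemma~\ref{le:local}. So it suffices
to show that
\begin{equation}\label{eq:ttail}
\PP_m(\tau\text{ is regular and }t_i(v)>x\text{ for some copy $v$ of }v^*)\le Lx^{-3i/2},\qquad i=1,2.
\end{equation}

Call a vertex of $\tau$ \emph{low} if it is within distance $s=2R+2$ of $v^*$ in $Q$. Deleting the low vertices splits $\tau$ into
subtrees. Let $x_1\ge x_2\ge x_3$ be their three largest sizes, a missing size counting as $1$. We claim that
\begin{equation}\label{eq:x23}
\PP_m(\tau\text{ is regular},\ x_2\ge a,\ x_3\ge b)\le L(ab)^{-3/2}\qquad(a,b\ge1).
\end{equation}
In a regular tree the low vertices have total degree at most some $J\le L$, and we may assume $m\ge2J$. Re-root at a corner of minimal
label and drop the conditioning on the size. This costs a factor $O(m^{5/2})$. The subtrees are then \emph{excursions}: Galton--Watson
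trees started $s$ above the root label, in which each branch is stopped when its label falls below the initial one. The vertices where
this happens are the \emph{exits}. In their order of discovery the excursions are independent and identically distributed.

For $x\le n$ an excursion has size $x$ and at most $J$ exits with probability at most $Lx^{-5/2}$. To see this, let the exits reproduce.
With probability at least $1/2$ this adds at most $CJ^2$ vertices. We then have a Galton--Watson tree of some size $y\in[x,x+CJ^2]$ whose
root label is within $CJ^2$ of the minimum. By re-rooting and Lemma~\ref{le:regular}, this has probability at most $y^{-3/2}\cdot L/y$ for
each $y$.

On the event in \eqref{eq:x23} there are at most $J$ excursions, each with at most $J$ exits. The three largest can be chosen in at most
$J^3$ ways. The largest has size at least $m/(2J)$. Given all other terms of the sequence of excursions, its size is confined to $O(J^2)$
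values, because the whole tree has $m$ vertices. It therefore contributes a factor $Lm^{-5/2}$. The other two contribute $La^{-3/2}$ and
$Lb^{-3/2}$. This proves \eqref{eq:x23}. In particular
\begin{equation}\label{eq:x23mean}
\EE_m\left[(x_2x_3)^{3/2};\ \tau\text{ regular}\right]\le L .
\end{equation}

Let $\tau$ be regular and let $T$ be a component containing $v^*$. Two vertices of $T$ in the same subtree are joined in $Q$ by a path at
distance at least $s$ from $v^*$. By (P) they are joined in $T$ by a chain avoiding $K(v^*,R)$, so they lie in the same hole. Since $T$ is
simple and planar, there are at most $L$ parts at $v^*$. After setting one of them aside, one has at most $Lx_2$ edges and the others have at
most $Lx_3$ edges each. Given $\tau$, the weights of the parts are independent, and by \eqref{eq:tail} a part with $j$ edges weighs more than
$x$ with probability $O((j/x)^{3/2})$. If $t_i(v^*)>x$, then $i$ of the parts not set aside weigh more than $x/L$. Now \eqref{eq:x23mean}
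gives \eqref{eq:ttail}.
\end{proof}

For $\varphi\in\{\df,\ve,\ed\}$ we put
\[
\Phi(\tau)=\sum_T\varphi(T),\qquad \Lambda(\tau)=\Big(\sum_{v\in\cT(M)}t_2(v)^p\Big)^{1/p},
\]
where $T$ runs over the $3$-connected components. Choosing $p$ close to $3$, we get for $m\le n$
\begin{equation}\label{eq:norms}
\|\Lambda\|_p\le n^{1/3+\eps},\qquad\|\Phi\|_p\le n^{1+\eps}.
\end{equation}
For the second bound apply \eqref{eq:def} with $H$ the set of all vertices.

\subsection{Splitting a tree}

\begin{lemma}\label{le:split}
Let $\tau$ have at most $n$ vertices. Split it into trees $\tau_1,\dots,\tau_j$ by deleting an edge or a vertex, and root each $\tau_i$ at the
corner where it was attached. If $\tau$ and all $\tau_i$ are regular, then the edge weights can be coupled so that
\[
\Big|\Phi(\tau)-\sum_i\Phi(\tau_i)\Big|\le n^{7/24+\eps}\Big(1+\Lambda(\tau)+\sum_i\Lambda(\tau_i)\Big).
\]
\end{lemma}

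\begin{proof}
Let $Q_i$ be the quadrangulation of $\tau_i$, with extra vertex $v_i^*$, and let $Q'$ be the disjoint union of the $Q_i$. Let $\cT$ and $\cT'$ be
the unions of the $3$-connected components belonging to $Q$ and $Q'$.

The corners of $\tau_i$ form an interval in the contour of $\tau$, which begins and ends at the root of $\tau_i$. For each label not exceeding that
of this root, mark the vertex at which the label first occurs in the interval. Let $S'$ consist of the marked vertices and the $v_i^*$. Let $S$
consist of the marked vertices, $v^*$, and the deleted vertex if there is one.

A corner that is followed by a smaller label within its interval has the same successor in $Q$ and in $Q'$. Every other corner has its successor in
$S$ in the first construction, and in $S'$ in the second. Hence $Q-S=Q'-S'$, with the same cyclic orders, and the distance from $S$ equals the distance
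from $S'$. Following successors shows that $S$ is connected in $Q$ and that $S'$ is connected in each $Q_i$. Both sets have at most $n^{1/4+\eps}$
vertices.

Call a vertex \emph{remote} if its distance from $S$ exceeds $c_0$. By Lemma~\ref{le:local}, $\cT$ and $\cT'$ agree on the copies of remote vertices. We
give corresponding edges between such copies the same weight. A component all of whose vertices are remote occurs in both $\cT$ and $\cT'$. We call the
other components \emph{touched}. By regularity, at most $n^{1/4+\eps}$ vertices and edges of $\cT$ or $\cT'$ involve a vertex that is not remote. This
settles the cases $\varphi=\ve$ and $\varphi=\ed$, and shows that there are at most $n^{1/4+\eps}$ touched components.

Let $\varphi=\df$. In each touched component $T$ of $\cT$ take a heaviest cycle, choose a vertex on it, and join this vertex to $S$ by a shortest path of
$Q$. This path has length $O(\operatorname{diam}T)$. Since $\sum_T\ed(T)\le3n$, regularity and H\"older's inequality bound the total length of these paths by
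\[
n^\eps\sum_{T\text{ touched}}\ed(T)^{1/4}\le n^{\eps}\,(n^{1/4})^{3/4}\,n^{1/4}=n^{7/16+\eps}.
\]
Add their vertices outside $S$ to $S'$, and let $U$ be the set of vertices of $Q'$ within distance $c_0+2$ of the result. Then $U$ is connected in each $Q_i$.
For a touched component $T'$ of $\cT'$, let $H(T')$ consist of the vertices of $T'$ that are equal or adjacent in $Q(T')$ to a vertex of $U$. By (P) this set
is linked. By regularity, $\sum_{T'}|H(T')|\le n^{7/16+\eps}$.

From each of the chosen cycles delete one edge at the chosen vertex, and all vertices that are not remote. What remains is a system in the touched components
$T'$ of $\cT'$, with its ends in the sets $H(T')$. An edge of $T'$ that is outside this system and has no end in $H(T')$ corresponds to an edge of a touched
component of $\cT$ that was missed by the chosen cycle. So Lemma~\ref{le:weighted} and H\"older's inequality give
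\[
\sum_i\Phi(\tau_i)-\Phi(\tau)\le\sum_{T'}\sum_{v\in H(T')}t_2(v)\le\left(n^{7/16+\eps}\right)^{1-1/p}\sum_i\Lambda(\tau_i).
\]
Here $\frac7{16}(1-\frac1p)<\frac7{24}$. The opposite inequality follows by exchanging the roles of $Q$ and $Q'$.
\end{proof}

\subsection{First and second moments}

\begin{lemma}\label{le:moments}
For each $\varphi\in\{\df,\ve,\ed\}$ there is a constant $\kappa$ such that $\EE_n(\Phi-\kappa n)^2=O(n^{5/4+\eps})$. For $\varphi=\ed$ we have $\kappa>0$.
\end{lemma}

\begin{proof}
Irregular trees can be ignored throughout, by \eqref{eq:norms} and H\"older's inequality. Put $a(n)=\EE_n\Phi$. Conditioning on the root colour biases the unrooted
tree by its number of corners of that colour. By Lemma~\ref{le:regular}(i) the density is $1+O(n^{-1/2+\eps})$ on regular trees. So by \eqref{eq:norms} this
conditioning changes $a(n)$ by $O(n^{1/2+\eps})$.

\emph{The mean.} Call an edge of $\tau$ \emph{balanced} if each side has at least $n/10$ vertices. For $n/10\le i\le9n/10$, the expected number of directed edges with
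$i$ vertices on the first side is
\[
\Theta\left(n\cdot i^{-3/2}(n-i)^{-3/2}\,n^{3/2}\right)=\Theta(n^{-1/2}).
\]
Choose a tree together with a directed balanced edge, with probability proportional to $\PP_n(\tau)$. Then $i$ takes each value with probability $\Theta(1/n)$. Given $i$
and the two root colours, the two sides are independent conditioned trees. The balanced edges form a subtree with at most ten leaves, so a regular tree has at most
$n^{1/2+\eps}$ of them. Hence the law of $\tau$ has density at most $n^\eps$ with respect to $\PP_n$ on regular trees, and at most $n$ in general. Lemma~\ref{le:split},
\eqref{eq:norms} and $\frac7{24}+\frac13=\frac58$ now give
\begin{equation}\label{eq:average}
\frac1n\sum_{n/10\le i\le9n/10}\delta(i,n-i)\le n^{5/8+\eps},\qquad\text{where }\delta(i,j)=|a(i+j)-a(i)-a(j)|.
\end{equation}

We remove the average by the self-correction argument of Blum, Luby and Rubinfeld~\cite{BLR}. Let $n/2\le n'\le2n$. Choose $i$ and $i'$ independently and uniformly in the
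middle thirds of $[0,n]$ and $[0,n']$, and put $j=n-i$, $j'=n'-i'$. Then
\[
\delta(n,n')\le\delta(i,j)+\delta(i',j')+\delta(i,i')+\delta(j,j')+\delta(i+i',j+j').
\]
By \eqref{eq:average} each term on the right has expectation $O(n^{5/8+\eps})$. So $\delta(n,n')=O(n^{5/8+\eps})$ whenever $n/2\le n'\le2n$. By the extension of Fekete's lemma
due to de Bruijn and Erd\H os~\cite{dBE}, $a(n)/n$ has a limit $\kappa$. Summing $2^{-h-1}\delta(2^hn,2^hn)$ over $h\ge0$ gives
\[
a(n)=\kappa n+O(n^{5/8+\eps}).
\]

\emph{The variance.} Let $\sigma(n)$ be the larger of the two values of $\|\Phi-\kappa n\|_2$ obtained by conditioning on the root colour. Delete a centroid of $\tau$, chosen at
random if there are two. The resulting trees have sizes $n_i\le n/2$ with sum $n-1$, and there are at most $\log^2n$ of them if $\tau$ is regular. Given their sizes and root colours
they are independent conditioned trees. Lemma~\ref{le:split} and the estimate of the mean yield
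\[
\sigma(n)\le(1+o(1))\max_{(n_i)}\Big(\sum_i\sigma(n_i)^2\Big)^{1/2}+O(n^{5/8+\eps}).
\]
For $\theta=5/8+\eps$ we have $\sum_in_i^{2\theta}\le2^{1-2\theta}n^{2\theta}$ and $2^{1-2\theta}<1$. Induction gives $\sigma(n)=O(n^\theta)$.

Finally, inserting an arbitrary map into a corner of a rooted $K_4$ shows, by (A), that the root edge belongs to a $3$-connected component with probability bounded below. So $\kappa>0$
for $\varphi=\ed$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:core}}

\begin{proof}
By Lemma~\ref{le:moments} there is a constant $\eta$ such that
\[
\Psi(M)=\sum_T\left(\varphi(T)-\eta\,\ed(T)\right)
\]
has second moment $O(m^{5/4+\eps})$ in the weighted map with $m$ edges. Let $F$ be a random filling, chosen with probability proportional to its weight in (A). Let $\bar F$ be the rooted map
obtained by joining its poles by an extra edge. By (A), $F$ has $m$ edges with probability $O(m^{-5/2})$, and
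\[
\EE\,\Psi(\bar F)^2=O\Big(\sum_mm^{-5/2}m^{5/4+\eps}\Big)<\infty .
\]

Substitute independent copies $F_1,\dots,F_{k-1}$ of $F$ for the non-root edges of $\mT_k$, and call the result $M$. Then
\[
\Psi(M)=\varphi(\mT_k)-\eta k+\sum_i\Psi(\bar F_i).
\]
Put $\kappa_\varphi=\eta-\EE\,\Psi(\bar F)$ and $f=\EE\,\ed(F)$. There is a constant $C$ such that, for $k\in I_n$, the event
\begin{equation}\label{eq:good}
|\ed(M)-fn|\le Cn^{2/3},\qquad|\Psi(M)-\varphi(\mT_k)+\kappa_\varphi k|\le C\sqrt n
\end{equation}
has probability at least $1/2$. It is independent of $\mT_k$ and of its edge weights.

By (A), each map produced in this way has probability $\Theta(k^{5/2})\lambda^{\ve(M)}\rho^{\ed(M)}$, and different values of $k$ produce different maps. Hence, for $x\ge2C\sqrt n$,
\[
\sum_{k\in I_n}\PP\left(|\varphi(\mT_k)-\kappa_\varphi k|>x\right)=O\Big(\sum_{|m-fn|\le Cn^{2/3}}\PP_{m+1}(|\Psi|>x/2)\Big).
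\]
Chebyshev's inequality gives \eqref{eq:core}. For smaller $x$ the bound is trivial.

By Lemmas~\ref{le:regular} and~\ref{le:holes}, with $\PP_m$-probability tending to one all components have diameter at most $m^{1/4+\eps}$ and satisfy $\max_vt_1(v)\le m^{2/3+\eps}$. By
Lemma~\ref{le:weighted}, prescribing an edge then costs at most $m^{11/12+\eps}$ in every component. The same comparison, using the first part of \eqref{eq:good}, proves the last statement.
\end{proof}

\section{Limit theorems}\label{sec:limit}

\subsection{$2$-connected maps and graphs}

We treat both models together, with the notation of (C).

\begin{prop}\label{pr:block}
There is $\gamma>0$ such that, for every $\delta>0$, it is rare that the circumference of $\mB_n$ differs from $\gamma n$ by more than $\delta n^{2/3}$.
\end{prop}

Choose a network with probability proportional to its weight in (C). Let $s$ be its size, and let $w$ be the length of a longest path between its poles. Then $1\le w\le s+1$ and
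$\PP(s=m)=O(m^{-5/2})$, so \eqref{eq:tail} holds. Substitute independent copies of this network for all edges of $\mT_k$. The resulting map or graph has size
\[
S_k=\chi\,\ve(\mT_k)+\sum_es_e,
\]
where $\chi=0$ for maps and $\chi=1$ for graphs. Its circumference is $\cir_w(\mT_k)$, unless a longer cycle lies within a single network. Put
\[
\theta=\EE w-\kappa_{\df},\qquad\sigma=\EE s+\chi\kappa_{\ve},\qquad\gamma=\theta/\sigma .
\]
By Proposition~\ref{pr:core}, outside rare events we have
\begin{align}
\cir_w(\mT_k)&=\theta k+\sum_e(w_e-\EE w)+O(k^{0.63}),\label{eq:circ}\\
S_k&=\sigma k+\sum_e(s_e-\EE s)+O(k^{0.63}).\label{eq:size}
\end{align}

\begin{lemma}\label{le:positive}
We have $\theta>0$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{pr:core} with all weights equal to $1$. Outside rare events the circumference of $\mT_k$ is $\theta_1k+O(k^{0.63})$ for some constant $\theta_1$. By the theorem of Chen and
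Yu~\cite{CY}, every $3$-connected planar graph with $N$ vertices has a cycle of length $\Omega(N^{\log_32})$. Since $\ve(\mT_k)\ge k/3$ and $\log_32=0.6309\ldots>0.63$, this forces $\theta_1>0$. Finally
$w\ge1$ gives $\theta\ge\theta_1$.
\end{proof}

\begin{lemma}\label{le:transfer}
Let $\cE_k$ be rare events concerning $\mT_k$ and its networks that do not depend on the root. Then it is rare that $\mB_n$ has a $3$-connected component with $k\ge\delta_0n$ edges for which $\cE_k$ holds.
\end{lemma}

\begin{proof}
By (A) and (C), the expected number of such components with exactly $k$ edges in $\mB_m$ is
\[
O\left((m/k)^{7/2}\right)\PP(\cE_k,\ S_k=m).
\]
Summing over $m\in I_n$, we have to show that
\[
\sum_{\delta_0n\le k\le6n}\PP(\cE_k,\ S_k\in I_n)=o(n^{2/3}).
\]
Put $y=|\sigma k-n|$ and fix a large constant $K$. The terms with $y\le Kn^{2/3}$ contribute $o(n^{2/3})$. In the other terms, $S_k\in I_n$ forces $|\sum_e(s_e-\EE s)|\ge y/4$ or
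$|\ve(\mT_k)-\kappa_{\ve}k|\ge y/4$. By truncation at $y$ and Chebyshev's inequality, the first event has probability $O(ny^{-3/2})$. These probabilities sum to $O(K^{-1/2}n^{2/3})$. By \eqref{eq:core}, the
probabilities of the second event sum to $O(n^{7/12+\eps})$. Now let $K\to\infty$.
\end{proof}

It remains to see that the two random sums in \eqref{eq:circ} and \eqref{eq:size} are asymptotically proportional. They are driven by the large networks, to which we can apply the law of large numbers.

\begin{lemma}\label{le:align}
We have $\PP(|w-\gamma s|>x)=o(x^{-3/2})$ as $x\to\infty$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. The two sums in \eqref{eq:circ} and \eqref{eq:size} are $o_p(k)$, and so is $\max_es_e$. Every edge of a network lies on a path between its poles. So (C), Lemma~\ref{le:transfer} and the last statement
of Proposition~\ref{pr:core} show that, outside rare events, $\mB_n$ has no cycle longer than $(\gamma+\delta)n$, and each of its edges lies on a cycle of length at least $(\gamma-\delta)n$.

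Condition a network on $s=m$ and add the edge between its poles. We obtain an edge-rooted $2$-connected object of size $m+1$ for maps and $m+2$ for graphs. Apart from the root, its law has bounded density with respect to
the uniform law. The longest cycle through the root edge has length $w+1$. Since $\delta$ was arbitrary, the probabilities $\PP(|w-\gamma s|>\delta s\mid s=m)$ tend to zero on average over $m\in I_n$. With
$\PP(s=m)=O(m^{-5/2})$ we get
\[
\PP(s\ge x,\ |w-\gamma s|>\delta s)=o(x^{-3/2}).
\]
Since $|w-\gamma s|=O(s+1)$, it follows that
\[
\PP(|w-\gamma s|>x)\le\PP(s>x/\delta)+o(x^{-3/2})=\left(O(\delta^{3/2})+o(1)\right)x^{-3/2}.
\]
Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:block}]
By Lemma~\ref{le:align}, truncation at $k^{2/3}$ and Chebyshev's inequality,
\[
\sum_e(w_e-\EE w)-\gamma\sum_e(s_e-\EE s)=o_p(k^{2/3}).
\]
By \eqref{eq:circ} and \eqref{eq:size} it is therefore rare that $|\cir_w(\mT_k)-\gamma S_k|>\delta k^{2/3}$. Since $\theta>0$ and $\max_es_e=o_p(k)$, it is also rare that a single network contains a cycle longer than
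$\cir_w(\mT_k)$. Now apply Lemma~\ref{le:transfer} and (C).
\end{proof}

\subsection{Proof of Theorems~\ref{Th1} and~\ref{Th2}}

\begin{proof}
For graphs we may condition on the vertex set of the largest connected component. It has $n-O_p(1)$ vertices and is then a uniform connected planar graph. So (D) applies in both models.

Let $X_n'$ be the circumference of the largest block. Fix $\delta>0$ and $K>0$, and let $q_m$ be the probability that the circumference of $\mB_m$ differs from $\gamma m$ by more than $\delta m^{2/3}$. By (D),
\[
\PP\left(|X_n'-\gamma Y_n|>\delta n^{2/3}\right)\le\PP\left(|Y_n-\alpha n|>Kn^{2/3}\right)+O(n^{-2/3})\sum_{|m-\alpha n|\le Kn^{2/3}}q_m .
\]
By Proposition~\ref{pr:block} the last term tends to zero. The first term is small when $K$ is large. Thus $X_n'=\gamma Y_n+o_p(n^{2/3})$.

Every cycle lies in a block. Since $\gamma>0$ and all other blocks have size $o_p(n)$, we have $X_n=X_n'$ with probability tending to one. This proves \eqref{eqTh2} and Theorem~\ref{Th1} with $c=\gamma\alpha$. The limit law
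follows from (D), with $c'=\gamma/b$.
\end{proof}

\end{document}
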